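\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{enumerate}

\newtheorem{MainTheorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}

\title[Complex and quaternionic affine inequalities]{Affine isoperimetric inequalities in complex and quaternionic vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Petty projection inequality is established for all complex projection bodies of Abardia and Bernig and for all of their quaternionic analogs, and the extremal bodies are determined. The corresponding sharp centroid, Orlicz and affine Sobolev inequalities are obtained as well. The proof uses optimal transport in place of symmetrization and includes the classical real inequalities.
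\end{abstract}

\thanks{{\it MSC classification}: 52A40, 52B45, 46E35, 49Q22}

\maketitle

\section{Introduction}

Let $\F$ be one of $\R,\C,\HH$, let $d$ be its real dimension, and let $W=\F^m$, with scalars acting from the left. We assume that the real dimension $n=dm$ of $W$ is at least $2$. The unit ball of $W$ is denoted by $B$, and the volume of the $k$-dimensional unit ball by $\kappa_k$. A convex body in $W$ is a compact convex set with non-empty interior.

Each compact convex set $C\subset\F$ gives rise to a projection body $\Pi_CK$ of a convex body $K$. Its support function is the mixed volume
\begin{displaymath}
 h(\Pi_CK,w)=V(K[n-1],Cw),\quad w\in W,
\end{displaymath}
where $Cw=\{cw\,|\,c\in C\}$. We write $\Pi_C^*K$ for the polar body.

If $C$ is a real interval, then $\Pi_C$ is a multiple of Minkowski's projection operator $\Pi$. Petty's projection inequality \cite{petty71} says that ellipsoids maximize the volume of $\Pi^*K$ among bodies of given volume. It is stronger than the Euclidean isoperimetric inequality. Together with its $L_p$ versions \cite{lyz00,hs09a} it is the source of the affine Sobolev inequalities \cite{zhang99,lyz02,hs09b}.

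For $\F=\C$ the operators $\Pi_C$ were introduced by Abardia and Bernig \cite{ab11}. In analogy with Ludwig's characterization of $\Pi$ \cite{ludwig02}, they showed that for $m\geq3$ these are the only continuous, translation invariant, $\SL(m,\C)$-contravariant Minkowski valuations. The goal they named was a complex-affine theory of isoperimetric and Sobolev inequalities.

Haberl \cite{haberl19} proved the complex projection inequality, and a complex form of the Busemann--Petty centroid inequality \cite{petty61}, for origin-symmetric $C$. Such a planar set is a zonoid, so that $\Pi_CK$ is an average of rotated copies of $\Pi K$ and the real inequalities can be applied. Wang and Liu \cite{wl21} obtained $L_p$ versions when $C$ is an asymmetric $L_p$ zonoid. The same averaging carries the recent solution of Petty's conjecture on the volume of $\Pi K$ \cite{cflxx,openai} over to zonoids $C$.

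Averaging does not reach a triangle in $\C$. In $\HH$ it does not even reach all symmetric sets, since a four-dimensional cross-polytope is not a zonoid. The higher-order inequalities of \cite{hlpry} allow arbitrary $C$, but they concern a body of which $\Pi_C^*K$ is only a lower-dimensional section.

Our main result settles the problem for every $C$. Let $\F_C$ be the real subalgebra of $\F$ generated by the products $a\bar b$ with $a,b\in C-C$. It equals $\R$ if $\dim C=1$, it is a copy of $\C$ if $\dim C=2$, and it equals $\HH$ if $\dim C\geq3$. An {\it $\F_C$-ellipsoid} is a translate of an ellipsoid which is invariant under the elements of modulus one in $\F_C$. We denote by $V_1$ the first intrinsic volume.

\begin{MainTheorem}\label{thm_petty}
Let $C\subset\F$ be a compact convex set with more than one point. Then every convex body $K\subset W$ satisfies
\begin{equation}\label{eq_petty}
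 \vol(K)^{n-1}\vol(\Pi_C^*K)\leq\left(\frac{n\kappa_n}{\kappa_{n-1}V_1(C)}\right)^n,
\end{equation}
with equality if and only if $K$ is an $\F_C$-ellipsoid.
\end{MainTheorem}

Thus every non-trivial valuation in the classification of \cite{ab11} satisfies a sharp affine isoperimetric inequality. The asymmetric sets give the stronger inequalities. Indeed, replacing $C$ by $\frac12(C-C)$ preserves the right hand side of \eqref{eq_petty} and, by the convexity of $t^{-n}$, does not increase the left hand side.

Theorem \ref{thm_petty} will be deduced from a centroid inequality. Let $p\geq1$ and $0\in C$. For a bounded measurable set $L\subset W$ of positive volume, define $\Gamma_{C,p}L$ by
\begin{displaymath}
 h(\Gamma_{C,p}L,u)^p=\frac1{\vol(L)}\int_Lh(Cx,u)^p\,dx,\quad u\in W.
\end{displaymath}

\begin{MainTheorem}\label{thm_centroid}
Let $p\geq1$ and let $C\subset\F$ be compact and convex with $0\in C\neq\{0\}$. Then
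\begin{displaymath}
 \frac{\vol(\Gamma_{C,p}L)}{\vol(L)}\geq\frac{\vol(\Gamma_{C,p}B)}{\vol(B)}.
\end{displaymath}
For a convex body $L$, equality holds if and only if $L$ is an $\F_{\bar C}$-ellipsoid centered at the origin, where $\bar C$ is the conjugate of $C$.
\end{MainTheorem}

The method applies to an arbitrary convex function $\Phi:\F\to\R$ in place of $h_C^p$. Let $\langle\cdot,\cdot\rangle$ be the $\F$-valued Hermitian product on $W$. If $K$ contains the origin in its interior and has surface area measure $S(K,\cdot)$, put
\begin{displaymath}
 N_K(w):=\frac1{n\vol(K)}\int_{S^{n-1}}\Phi\left(\frac{\langle u,w\rangle}{h_K(u)}\right)h_K(u)\,dS(K,u).
\end{displaymath}
Let $L^\star$ denote the centered ball with the same volume as $L$.

\begin{MainTheorem}\label{thm_orlicz}
Let $\Phi:\F\to\R$ be convex and let $K\subset W$ be a convex body with the origin in its interior.
\begin{enumerate}[i)]
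\item For every bounded measurable set $L\subset W$ of positive volume,
\begin{displaymath}
 \int_LN_K(w)\,dw\geq\int_{L^\star}N_{K^\star}(w)\,dw.
\end{displaymath}
\item If $\F=\R$ or $\F=\C$, then for every $t\in\R$,
\begin{displaymath}
 \vol\{N_K\leq t\}\leq\vol\{N_{K^\star}\leq t\}.
\end{displaymath}
\end{enumerate}
\end{MainTheorem}

For $\F=\R$ the two parts contain the Orlicz centroid inequality \cite{lyz10b} and the Orlicz projection inequality \cite{lyz10a} of Lutwak, Yang and Zhang. If $\Phi=h_C^p$, then by homogeneity part i) with $L=\{N_K\leq1\}$ gives the conclusion of ii) over all three fields. This is the $L_p$ projection inequality for arbitrary $C\ni0$.

To state the functional inequalities, let $\sigma$ be the uniform probability measure on $S^{n-1}$. For $f\in C_c^\infty(W)$, $f\neq0$, set
\begin{displaymath}
 \mathcal E_{C,p}(f):=\frac1b\left(\int_{S^{n-1}}\left(\int_Wh_C(\langle\nabla f(x),w\rangle)^p\,dx\right)^{-n/p}d\sigma(w)\right)^{-1/n},
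\end{displaymath}
where $b^p=\int h_C(w_1)^p\,d\sigma(w)$. This energy is invariant under volume preserving $\F$-affine maps. By Jensen's inequality it is at most $\|\nabla f\|_p$, and the two agree for radial $f$.

\begin{MainTheorem}\label{thm_sobolev}
Let $p$ and $C$ be as in Theorem \ref{thm_centroid}.
\begin{enumerate}[i)]
\item P\'olya--Szeg\H{o} principle. If $f\geq0$ and $f^\star$ is its symmetric decreasing rearrangement, then $\mathcal E_{C,p}(f)\geq\|\nabla f^\star\|_p$.
\item Sobolev inequality. If $p<n$ and $a_{n,p}$ is the best constant in $\|\nabla f\|_p\geq a_{n,p}\|f\|_{np/(n-p)}$, then
\begin{displaymath}
 \mathcal E_{C,p}(f)\geq a_{n,p}\|f\|_{np/(n-p)}.
\end{displaymath}
\end{enumerate}
Both inequalities are sharp.
\end{MainTheorem}

Let us describe the proof. Steiner symmetrization is of no use when $\dim C\geq2$, because the symmetral of a complex ellipsoid need not be a complex ellipsoid; this obstruction was pointed out by Saroglou and Wannerer \cite{sw24} for a related problem. We use the Brenier map from $B$ to $L$ to define a map from $S^{n-1}$ into the centroid body of $L$. The main step is to extend this map to $B$, by adding four real dimensions to $W$. The derivative of the extension turns out to be a positive combination of rotated Hessians of the Brenier potential. These Hessians have constant determinant, and Minkowski's determinant inequality gives the volume bound.

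Several ingredients have antecedents. The combination of a transport map with a determinant inequality is standard in Euclidean problems, see \cite{mccann97,cnv04}. The formula for the derivative is a compactly supported analog of Price's Gaussian identity \cite{price58}, whose positivity for convex functions underlies Hu's correlation inequality \cite{hu97}. Testing with the subgradient which is optimal for the ball generalizes the sign test of \cite{openai}, where it is estimated by spherical harmonics. The passage from centroid to projection inequalities is due to Lutwak \cite{lutwak86}, and the passage to Sobolev inequalities to Haddad, Jim\'enez and Montenegro \cite{hjm16}.


\section{Background and conventions}

\subsection{Scalar products}

On $\F^k$ we use $\langle x,y\rangle=\sum_jx_j\bar y_j$ and the Euclidean product $x\cdot y=\re\langle x,y\rangle$. Gradients, determinants, spans and dimensions of sets refer to the real structure. For $c\in\F$,
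\begin{equation}\label{eq_pairing}
 x\cdot(cy)=\langle x,y\rangle\cdot c=(\bar cx)\cdot y.
\end{equation}
In particular $h(Cx,u)=h_C(\langle u,x\rangle)$. The operator $J_c:x\mapsto cx$ has transpose $J_{\bar c}$ and is orthogonal if $|c|=1$.

A {\it unitary} map is an $\F$-linear isometry. Unitary maps preserve $\langle\cdot,\cdot\rangle$ and act transitively on the unit sphere.

\subsection{Mixed volumes}

The following facts can be found in \cite{schneider14}. For a convex body $K$ and a compact convex set $M$,
\begin{displaymath}
 V(K[n-1],M)=\frac1n\int_{S^{n-1}}h_M\,dS(K,\cdot),\qquad V(B[n-1],M)=\frac{\kappa_{n-1}}nV_1(M).
\end{displaymath}
Minkowski's first inequality states that
\begin{equation}\label{eq_mink}
 V(K[n-1],M)^n\geq\vol(K)^{n-1}\vol(M).
\end{equation}
If $M$ is a convex body, equality holds only if $K$ and $M$ are homothetic.

Since $Cx$ is congruent to $|x|C$, integration over the sphere gives
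\begin{equation}\label{eq_width}
 V_1(\Gamma_{C,1}L)=\frac{V_1(C)}{\vol(L)}\int_L|x|\,dx.
\end{equation}
If $N$ is positive and continuous off the origin and homogeneous of degree $p$, then in polar coordinates
\begin{equation}\label{eq_polar}
 \frac1{\vol\{N\leq1\}}\int_{\{N\leq1\}}N(x)\,dx=\frac n{n+p}.
\end{equation}

\subsection{Positive definite operators}

Let $\nu\neq0$ be a finite measure of total mass $|\nu|$, and let $A$ be a $\nu$-integrable function whose values are symmetric positive definite operators on $W$ with $\det A\geq1$. Minkowski's determinant inequality says that
\begin{equation}\label{eq_det}
 \det\left(\int A\,d\nu\right)^{1/n}\geq|\nu|,
\end{equation}
with equality only if $A$ is constant $\nu$-almost everywhere. To see this, put $H=\int A\,d\nu$ and integrate $\frac1n\tr(H^{-1}A)\geq\det(H^{-1}A)^{1/n}$. We also use the equivalent fact that $\det^{1/n}$ is superadditive on positive semidefinite operators.

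Fix an orthonormal basis $e_1,\ldots,e_d$ of $\F$. Let $Q=(Q_{ij})$ be a positive semidefinite operator on $\F$ of trace one, with orthonormal eigenvectors $q_k$ and eigenvalues $\lambda_k$. We set
\begin{equation}\label{eq_star}
 Q\ast A:=\sum_{i,j}Q_{ij}J_{e_i}AJ_{\bar e_j}=\sum_k\lambda_kJ_{q_k}AJ_{q_k}^{-1}.
\end{equation}
This is a convex combination of orthogonal conjugates of $A$.

\subsection{The Brenier map}

\begin{Theorem}[Brenier \cite{brenier91}, McCann \cite{mccann97}, Caffarelli \cite{caffarelli92}]\label{thm_brenier}
Let $L\subset W$ be bounded and measurable with $\vol(L)=\kappa_n$. There is a Lipschitz convex function $\varphi$ on $W$ such that $\nabla\varphi$ pushes the Lebesgue measure on $B$ forward to the Lebesgue measure on $L$. The density of the absolutely continuous part of $D^2\varphi$ has determinant one almost everywhere in $B$. If $L$ is a convex body, then $\varphi$ is smooth in the interior of $B$.
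\end{Theorem}

See also \cite{figalli17} for the last statement. We call $\varphi$ the {\it Brenier potential} of $L$.


\section{The centroid and projection inequalities}

Throughout this section $\Phi:\F\to\R$ is convex. Its gradient $\nabla\Phi=\sum_i\Phi_ie_i$ exists almost everywhere and is locally bounded. It takes values in $\F$, so it can be multiplied with vectors in $W$. The distributional Hessian has the form $\Phi_{ij}=Q_{ij}\,\mu$, where $\mu=\Delta\Phi$ is a non-negative Radon measure and $Q(z)$ is positive semidefinite of trace one.

Let $\eta$ be a bounded radial probability density on $B$ and let $\varphi$ be a Lipschitz function on $W$. For $v\in S^{n-1}$ we define
\begin{align*}
 G_\eta(v)&:=\int_B\eta(x)\,\nabla\Phi(\langle v,x\rangle)\,\nabla\varphi(x)\,dx\in W,\\
 \alpha_\eta&:=\int_B\eta(x)\,\nabla\Phi(\langle v,x\rangle)\cdot\langle v,x\rangle\,dx\in\R.
\end{align*}
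The map $G_\eta$ is continuous by dominated convergence, and $\alpha_\eta$ does not depend on $v$. By \eqref{eq_pairing},
\begin{equation}\label{eq_test}
 u\cdot G_\eta(v)=\int_B\eta(x)\,\nabla\Phi(\langle v,x\rangle)\cdot\langle u,\nabla\varphi(x)\rangle\,dx.
\end{equation}
Our aim is a lower bound for the volume of $P_\eta:=\conv G_\eta(S^{n-1})$.

\begin{Definition}
A probability density $\eta$ on $W$ is {\em admissible} if
\begin{displaymath}
 \eta(x)=-2\int_{\F^l}\rho'(|x|^2+|y|^2)\,dy
\end{displaymath}
for some $l\geq1$ and some smooth $\rho\geq0$ with compact support in $(0,1)$.
\end{Definition}

Polar coordinates in $\F^l$ give
\begin{equation}\label{eq_eta}
 \eta(x)=2\pi\rho(|x|^2)\ \text{ if }dl=2,\qquad
 \eta(x)=2\pi^2\int_{|x|^2}^\infty\rho(\tau)\,d\tau\ \text{ if }dl=4.
\end{equation}
The second choice is possible over all three fields. For $k\geq3$ we fix $\rho_k\geq0$ with support in $(1-\frac2k,1-\frac1k)$ and integral $(2\pi^2\kappa_n)^{-1}$, and let $\eta_k$ be the corresponding density with $dl=4$, normalized to have mass one. We absorb the normalizing factor, which tends to $1$, into $\rho_k$. Then $\eta_k$ converges in $L^1$ to the uniform density $\kappa_n^{-1}1_B$. For the uniform density we simply write $G$, $\alpha$ and $P$.

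Put $\tilde W=W\oplus\F^l$, write its elements as $X=(x,y)$ with $y=(y_1,\ldots,y_l)$, and let $\pi_WX=x$. For $v\in B$ set
\begin{displaymath}
 s=\sqrt{1-|v|^2},\qquad\tilde v=(v,s,0,\ldots,0),\qquad Z_v(X)=\langle\tilde v,X\rangle=\langle v,x\rangle+s\bar y_1.
\end{displaymath}
Since $\tilde v$ is a unit vector, $Z_v$ identifies $(\ker Z_v)^\perp$ isometrically with $\F$. Let $\mu_v=\Delta(\Phi\circ Z_v)$, which is the product of $\mu$ and the Lebesgue measure on $\ker Z_v$.

\begin{Lemma}\label{lemma_lift}
Let $\eta$ be admissible, with $\rho$ supported in $(0,R^2)$, and let $\varphi$ be smooth on $\{|x|<R\}$. Then $G_\eta$ has a continuous extension to $B$ which is smooth in the interior and satisfies there
\begin{equation}\label{eq_derivative}
 DG_\eta(v)=\int_{\tilde W}\rho(|X|^2)\;Q(Z_v(X))\ast D^2\varphi(x)\;d\mu_v(X).
\end{equation}
Moreover, for all $v\in B$,
\begin{equation}\label{eq_mass}
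 \int_{\tilde W}\rho(|X|^2)\,d\mu_v(X)=\alpha_\eta.
\end{equation}
\end{Lemma}

\proof
Put $\omega(X)=-2\rho'(|X|^2)$. For a unit vector $Y\in\tilde W$ define
\begin{displaymath}
 \tilde G(Y):=\int_{\tilde W}\omega(X)\,\nabla\Phi(\langle Y,X\rangle)\,\nabla\varphi(\pi_WX)\,dX.
\end{displaymath}
If $U$ is a unitary map of $\tilde W$, a change of variables gives
\begin{equation}\label{eq_rotate}
 \tilde G(UY)=\int_{\tilde W}\omega(X)\,\nabla\Phi(\langle Y,X\rangle)\,\nabla\varphi(\pi_WUX)\,dX.
\end{equation}
The right hand side is smooth in $U$, hence $\tilde G$ is smooth on the unit sphere. If $|v|=1$, then $s=0$, and integration over $y$ shows that $\tilde G(\tilde v)=G_\eta(v)$. We take $v\mapsto\tilde G(\tilde v)$ as the extension.

Let $|v|<1$ and $a\in W$. Consider the $\F$-linear map
\begin{displaymath}
 T(x,y):=\left(\frac{y_1a}s,\ -\frac{\langle x,a\rangle}s+\frac{y_1\im\langle v,a\rangle}{s^2},\ 0,\ldots,0\right),
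\end{displaymath}
where $\im z=z-\re z$. By \eqref{eq_pairing} we have $x\cdot(y_1a)=\langle x,a\rangle\cdot y_1$, and $y_1\cdot(y_1z)=0$ for imaginary $z$. Therefore $X\cdot TX=0$, so that $e^{tT}$ is unitary for real $t$. Furthermore
\begin{displaymath}
 T\tilde v=\left(a,-\frac{v\cdot a}s,0,\ldots,0\right)
\end{displaymath}
is the derivative of $v\mapsto\tilde v$ in the direction $a$. Differentiating \eqref{eq_rotate} with $U=e^{tT}$ at $t=0$ yields
\begin{displaymath}
 DG_\eta(v)a=\frac1s\int_{\tilde W}\omega(X)\,\nabla\Phi(Z_v(X))\,\big(D^2\varphi(x)(y_1a)\big)\,dX.
\end{displaymath}

Write $\bar y_1=\sum_jt_je_j$. Then $y_1a=\sum_jt_jJ_{\bar e_j}a$ and $\omega(X)t_j=-\partial_{t_j}\rho(|X|^2)$, so
\begin{displaymath}
 DG_\eta(v)=-\frac1s\sum_{i,j}\int_{\tilde W}\partial_{t_j}\big(\rho(|X|^2)\big)\,\Phi_i(Z_v(X))\,J_{e_i}D^2\varphi(x)J_{\bar e_j}\,dX.
\end{displaymath}
The factor $D^2\varphi(x)$ does not depend on $t_j$, while $\partial_{t_j}(\Phi_i\circ Z_v)=s\,(Q_{ij}\circ Z_v)\,\mu_v$ in the sense of distributions. Integration by parts gives \eqref{eq_derivative}.

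The left hand side of \eqref{eq_mass} is independent of $v$ by unitary invariance. For $|v|=1$ it equals
\begin{displaymath}
 -\int_{\tilde W}\nabla\big(\rho(|X|^2)\big)\cdot\nabla(\Phi\circ Z_v)\,dX=\int_{\tilde W}\omega(X)\,\nabla\Phi(Z_v(X))\cdot Z_v(X)\,dX,
\end{displaymath}
and integration over $y$ gives $\alpha_\eta$.
\endproof

\begin{Proposition}\label{prop_volume}
Let $L$ be bounded and measurable with $\vol(L)=\kappa_n$, and let $\varphi$ be its Brenier potential. If $\eta$ is admissible or uniform on $B$, then $\alpha_\eta\geq0$ and
\begin{displaymath}
 \vol(P_\eta)\geq\alpha_\eta^n\kappa_n.
\end{displaymath}
\end{Proposition}

\proof
Let $\eta$ be admissible, with $\rho$ supported in $(0,R^2)$, $R<1$. By \eqref{eq_mass} we have $\alpha_\eta\geq0$, and we may assume $\alpha_\eta>0$.

Consider first any convex $\varphi$ which is smooth with $\det D^2\varphi\geq1$ on $\{|x|<R\}$. By Lemma \ref{lemma_lift}, \eqref{eq_star} and \eqref{eq_det}, the operator $DG_\eta(v)$ is symmetric and positive definite, and
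\begin{equation}\label{eq_jacobian}
 \det DG_\eta(v)\geq\alpha_\eta^n,\quad|v|<1.
\end{equation}
Hence $G_\eta$ is strictly monotone, and thus injective, in the interior of $B$. For $u\neq0$ the function $u\cdot G_\eta$ has no interior critical point, so it attains its maximum on $S^{n-1}$. This means that $G_\eta(B)\subset P_\eta$, and therefore
\begin{equation}\label{eq_area}
 \vol(P_\eta)\geq\int_B\det DG_\eta(v)\,dv\geq\alpha_\eta^n\kappa_n.
\end{equation}

Now let $\varphi$ be the Brenier potential and let $\varphi_\varepsilon$ be its convolution with a non-negative mollifier supported in $\varepsilon B$, $\varepsilon<1-R$. The singular part of $D^2\varphi$ is positive semidefinite, so Theorem \ref{thm_brenier} and \eqref{eq_det} give $\det D^2\varphi_\varepsilon\geq1$ on $\{|x|<R\}$. As $\varepsilon\to0$, the gradients converge in $L^1(B)$. The corresponding maps $G_\eta$ thus converge uniformly on $S^{n-1}$, their convex hulls converge in the Hausdorff metric, and the inequality passes to the limit.

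In the same way $P_{\eta_k}\to P$ and $\alpha_{\eta_k}\to\alpha$, which settles the uniform case.
\endproof

\begin{Proposition}\label{prop_equality}
Let $\Phi=h_C^p$ with $p\geq1$ and $0\in C\neq\{0\}$. Let $L$ be a convex body of volume $\kappa_n$ such that $\vol(P)=\alpha^n\kappa_n$. Then $\nabla\varphi(x)=Ax+x_0$ in the interior of $B$, where $A$ is symmetric positive definite and commutes with $J_c$ for all $c\in\F_{\bar C}$.
\end{Proposition}

\proof
By Theorem \ref{thm_brenier}, $\varphi$ is smooth in the interior of $B$. Hence \eqref{eq_derivative}, \eqref{eq_jacobian} and \eqref{eq_area} hold for $\varphi$ itself and each $\eta_k$. We first compute the weights in \eqref{eq_derivative} at $v=0$, and then show that \eqref{eq_det} must be an equality there.

\textsc{Step 1:} On $\F^l\cong\R^4$ the function $t_j\Phi_i(\bar y_1)$ is homogeneous of degree $p$. Integration by parts and polar coordinates give, for $\psi\in C_c^\infty(\R)$,
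\begin{equation}\label{eq_radial}
\begin{split}
 \int_{\F^l}\psi(|y|^2)\Phi_{ij}(\bar y_1)\,dy&=-2\int_{\F^l}\psi'(|y|^2)\,t_j\Phi_i(\bar y_1)\,dy\\
 &=M_{ij}\int_0^\infty\psi(\tau)\tau^{p/2}\,d\tau.
\end{split}
\end{equation}
Here the first integral is taken in the sense of measures, and $M$ is a positive semidefinite matrix independent of $\psi$.

A vector $a\in\F$ lies in the kernel of $M$ if and only if the measure $\partial_a^2\Phi$ vanishes, that is, if and only if $\Phi$ is affine on the lines parallel to $a$. Since $\Phi\geq0$, it is then constant on these lines, which is equivalent to $a\perp C$. Thus $Q_0:=M/\tr M$ is well defined and its range is $\spa C$.

By the choice of $\rho_k$, the functions
\begin{displaymath}
 \theta_k(x):=\tr M\int_0^\infty\rho_k(|x|^2+\tau)\tau^{p/2}\,d\tau
\end{displaymath}
converge uniformly on $B$ to a positive multiple $\theta$ of $(1-|x|^2)^{p/2}$.

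\textsc{Step 2:} Let $\chi:W\to[0,1]$ be continuous, non-zero, and compactly supported in the interior of $B$. Let $H_k(v)$ and $\gamma_k(v)$ be the integrals in \eqref{eq_derivative} and \eqref{eq_mass} for $\rho_k$, with the factor $\chi(x)$ inserted. Applying \eqref{eq_det} to the remaining part, which carries the factor $1-\chi$, we obtain
\begin{equation}\label{eq_split}
 \det(DG_{\eta_k}(v))^{1/n}\geq\det(H_k(v))^{1/n}+\alpha_{\eta_k}-\gamma_k(v).
\end{equation}
Equation \eqref{eq_radial} with $\psi=\rho_k(|x|^2+\cdot)$ shows that
\begin{displaymath}
 H_k(0)\to H:=\int_B\chi\theta\;Q_0\ast D^2\varphi\,dx,\qquad\gamma_k(0)\to\gamma:=\int_B\chi\theta\,dx.
\end{displaymath}

The functions $H_k$ and $\gamma_k$ are continuous at $v=0$, uniformly in $k$. Indeed, choose unitary maps $U_v$ with $U_v\tilde0=\tilde v$ and $U_v\to\mathrm{Id}$ as $v\to0$. After the substitution $X\mapsto U_vX$, the only dependence on $v$ is that $\chi D^2\varphi$ and $\chi$ are evaluated at $\pi_WU_vX$. These two functions are uniformly continuous, and the total masses $\alpha_{\eta_k}$ are bounded.

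Suppose that $\det(H)^{1/n}>\gamma$. By \eqref{eq_split} there are $\varepsilon>0$ and a neighborhood of $0$ on which $\det(DG_{\eta_k})^{1/n}\geq\alpha_{\eta_k}+\varepsilon$ for all large $k$. Using \eqref{eq_jacobian} elsewhere and letting $k\to\infty$ in \eqref{eq_area}, we get $\vol(P)>\alpha^n\kappa_n$, a contradiction.

Hence $H$ gives equality in \eqref{eq_det}. Let $q_1,\ldots,q_r$ be an orthonormal basis of $\spa C$ consisting of eigenvectors of $Q_0$. By \eqref{eq_star} and continuity, the operators $J_{q_j}D^2\varphi(x)J_{q_j}^{-1}$ with $1\leq j\leq r$ and $\chi(x)>0$ all coincide. Since $\chi$ is arbitrary, $D^2\varphi$ is a constant operator $A$ which commutes with every $J_{\bar q_iq_j}$. The elements $\bar q_iq_j$ generate $\F_{\bar C}$.
\endproof

\proof[Proof of Theorem \ref{thm_centroid}]
By scaling we may assume $\vol(L)=\kappa_n$. We have $\Gamma_{C,p}B=rB$, where
\begin{displaymath}
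 r^p=\frac1{\kappa_n}\int_Bh_C(\langle v,x\rangle)^p\,dx>0,\quad v\in S^{n-1}.
\end{displaymath}
Take $\Phi=h_C^p$. Euler's relation gives $\alpha=pr^p$. Since $\nabla h_C(z)\in C$, we have
\begin{displaymath}
 \nabla\Phi(z)\cdot\xi\leq p\,h_C(z)^{p-1}h_C(\xi)
\end{displaymath}
for almost all $z$ and all $\xi$. By \eqref{eq_test}, H\"older's inequality and the transport property,
\begin{equation}\label{eq_holder}
\begin{split}
 u\cdot G(v)&\leq\frac p{\kappa_n}\int_Bh_C(\langle v,x\rangle)^{p-1}h_C(\langle u,\nabla\varphi(x)\rangle)\,dx\\
 &\leq pr^{p-1}h(\Gamma_{C,p}L,u).
\end{split}
\end{equation}
Thus $P\subset pr^{p-1}\Gamma_{C,p}L$, and Proposition \ref{prop_volume} yields $\vol(\Gamma_{C,p}L)\geq r^n\kappa_n$.

Suppose that $L$ is a convex body and that equality holds. Then $P=pr^{p-1}\Gamma_{C,p}L$, and by Proposition \ref{prop_equality} the body $L=AB+x_0$ is an $\F_{\bar C}$-ellipsoid. It remains to show that $x_0=0$.

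\noindent{\bf Case $p>1$.} For each $u$ there is some $v$ for which both inequalities in \eqref{eq_holder} are equalities. By the equality case of H\"older's inequality, $h_C(\langle u,Ax+x_0\rangle)$ is a multiple of $h_C(\langle v,x\rangle)$ on $B$. Taking $x=0$ gives $h(Cx_0,u)=0$ for all $u$, so $x_0=0$.

\noindent{\bf Case $p=1$.} The mean of $\nabla\Phi(\langle v,x\rangle)$ over $B$ does not depend on $v$. Hence $\Gamma_{C,1}L=P$ is a translate of the set $P$ belonging to $AB$, which is contained in $\Gamma_{C,1}(AB)$. By \eqref{eq_width} and the symmetry of $AB$,
\begin{displaymath}
 \int_{AB}\frac{|x+x_0|+|x-x_0|}2\,dx\leq\int_{AB}|x|\,dx.
\end{displaymath}
This forces $x_0=0$.

Conversely, let $L=AB$ be a centered $\F_{\bar C}$-ellipsoid with $A$ symmetric positive definite. Then $A$ commutes with $J_c$ for $c\in\F_{\bar C}$. Choose $q\in\spa C$ with $|q|=1$. Since $\bar qC\subset\F_{\bar C}$, we have $C(Ax)=J_qAJ_{\bar q}(Cx)$. Therefore
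\begin{equation}\label{eq_ellipsoid}
 \Gamma_{C,p}L=J_qAJ_{\bar q}\,\Gamma_{C,p}B=rJ_qL,
\end{equation}
and equality holds.
\endproof

\proof[Proof of Theorem \ref{thm_petty}]
Translating $C$ does not change $\Pi_C$, so we may assume $0\in C$. As $C$ contains a segment, $h(\Pi_CK,w)>0$ for $w\neq0$, and $L:=\Pi_C^*K$ is a convex body. By Fubini's theorem and \eqref{eq_polar},
\begin{equation}\label{eq_duality}
 V(K[n-1],\Gamma_{C,1}L)=\frac1{\vol(L)}\int_Lh(\Pi_CK,x)\,dx=\frac n{n+1}.
\end{equation}
By \eqref{eq_width}, the radius of $\Gamma_{C,1}B$ is
\begin{equation}\label{eq_radius}
 r=\frac{\kappa_{n-1}V_1(C)}{(n+1)\kappa_n}.
\end{equation}
From \eqref{eq_mink} and Theorem \ref{thm_centroid} we deduce
\begin{displaymath}
 \left(\frac n{n+1}\right)^n\geq\vol(K)^{n-1}\vol(\Gamma_{C,1}L)\geq r^n\vol(K)^{n-1}\vol(L),
\end{displaymath}
which is \eqref{eq_petty}.

Fix $q\in\spa C$ with $|q|=1$. The algebras $\F_{\bar C}$ and $\F_C$ are generated by $\bar qC$ and $C\bar q$ respectively, so $\F_C=q\F_{\bar C}\bar q$. If equality holds in \eqref{eq_petty}, then $L$ is a centered $\F_{\bar C}$-ellipsoid and $K$ is homothetic to $\Gamma_{C,1}L$. By \eqref{eq_ellipsoid}, $K$ is homothetic to $J_qL$, which is an $\F_C$-ellipsoid.

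Conversely, let $K$ be a translate of $AB$, where $A$ is symmetric positive definite and commutes with $J_c$ for $c\in\F_C$. Then $A^{-1}(Cw)=(C\bar q)A^{-1}(qw)$, and hence
\begin{displaymath}
 h(\Pi_CK,w)=\det A\;\frac{\kappa_{n-1}V_1(C)}n\,|A^{-1}(qw)|.
\end{displaymath}
This gives equality in \eqref{eq_petty}.
\endproof


\section{Further geometric and functional inequalities}

Proposition \ref{prop_volume} does not require $\Phi$ to be homogeneous. We now use it in this generality.

\proof[Proof of Theorem \ref{thm_orlicz}]
Dilating $K$ or $L$ amounts to replacing $\Phi$ by $\Phi(\lambda\,\cdot)$ for some $\lambda>0$. We may therefore assume $\vol(K)=\vol(L)=\kappa_n$. Let $\varphi$ be the Brenier potential of $L$, let $\eta$ be admissible or uniform, and put
\begin{displaymath}
 \beta_\eta:=\int_B\eta(x)\Phi(\langle v,x\rangle)\,dx=\int_B\eta(x)N_B(x)\,dx,\quad v\in S^{n-1}.
\end{displaymath}
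We apply $\Phi(\xi)\geq\Phi(z)+\nabla\Phi(z)\cdot(\xi-z)$ with $z=\langle v,x\rangle$ and $\xi=\langle u,\nabla\varphi(x)\rangle/h_K(u)$. Integrating against $\eta$, using \eqref{eq_test} and maximizing over $v$, we find
\begin{displaymath}
 \int_B\eta(x)\,\Phi\left(\frac{\langle u,\nabla\varphi(x)\rangle}{h_K(u)}\right)dx\geq\beta_\eta-\alpha_\eta+\frac{h(P_\eta,u)}{h_K(u)}.
\end{displaymath}
Next we integrate against the probability measure $(n\kappa_n)^{-1}h_K\,dS(K,\cdot)$. By \eqref{eq_mink} and Proposition \ref{prop_volume},
\begin{equation}\label{eq_master}
 \int_B\eta(x)N_K(\nabla\varphi(x))\,dx\geq\beta_\eta-\alpha_\eta+\frac{V(K[n-1],P_\eta)}{\kappa_n}\geq\beta_\eta.
\end{equation}
For the uniform density this is part i).

For part ii), let $L$ be a bounded measurable subset of $\{N_K\leq t\}$ of positive volume, and normalize as above. Since $\nabla\varphi(x)\in L$ for almost all $x\in B$, \eqref{eq_master} gives $\beta_\eta\leq t$. As $d\leq2$, we may use $dl=2$ in \eqref{eq_eta} and let $\eta$ concentrate near $S^{n-1}$. The function $N_B$ is radial and continuous, so $N_B\leq t$ on $S^{n-1}$. By convexity $N_B\leq t$ on $B$. Thus $\vol(L)\leq\vol\{N_B\leq t\}$, and the claim follows by taking the supremum over $L$.
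\endproof

For the next proof we recall the anisotropic P\'olya--Szeg\H{o} inequality. If $M$ is a convex body with the origin in its interior and $0\leq f\in W^{1,p}(\R^n)$, then
\begin{equation}\label{eq_ps}
 \int h_M(\pm\nabla f)^p\,dx\geq\left(\frac{\vol(M)}{\kappa_n}\right)^{p/n}\|\nabla f^\star\|_p^p.
\end{equation}
See \cite{aftl97} for symmetric $M$ and \cite{vs06} for the general case.

\proof[Proof of Theorem \ref{thm_sobolev}]
Put $N(w):=\int_Wh_C(\langle\nabla f,w\rangle)^p\,dx$. For $0\neq c\in C$, the function $h_C(\langle\nabla f,w\rangle)$ dominates the positive part of the derivative of $f$ in the direction $cw$. Hence $N(w)>0$ for $w\neq0$. Let $L:=\{N\leq1\}$ and $M:=\Gamma_{C,p}L$. Both contain the origin in their interiors, and
\begin{displaymath}
 \vol(L)=\kappa_n\big(b\,\mathcal E_{C,p}(f)\big)^{-n}.
\end{displaymath}
The radius $r$ of $\Gamma_{C,p}B$ satisfies $r^p=\frac n{n+p}b^p$. Theorem \ref{thm_centroid} therefore gives
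\begin{displaymath}
 \left(\frac{\vol(M)}{\kappa_n}\right)^{p/n}\geq\frac n{n+p}\,\mathcal E_{C,p}(f)^{-p}.
\end{displaymath}
On the other hand, by Fubini's theorem and \eqref{eq_polar},
\begin{displaymath}
 \frac n{n+p}=\int_Wh_M(\nabla f)^p\,dx=\int_Wh_M(\nabla f_+)^p\,dx+\int_Wh_M(-\nabla f_-)^p\,dx,
\end{displaymath}
where $f_\pm$ are the positive and negative parts of $f$. With \eqref{eq_ps} we obtain
\begin{displaymath}
 \mathcal E_{C,p}(f)^p\geq\|\nabla f_+^\star\|_p^p+\|\nabla f_-^\star\|_p^p.
\end{displaymath}
This contains i). Part ii) follows from the Euclidean Sobolev inequality for $f_\pm^\star$, since $\|f_+\|_q^p+\|f_-\|_q^p\geq\|f\|_q^p$ for $q\geq p$. Radially decreasing functions give equality in i), and ii) is sharp because $\mathcal E_{C,p}(f)\leq\|\nabla f\|_p$.
\endproof

We close with two further consequences of Theorem \ref{thm_centroid}. The mixed projection body of \cite{ab11} has support function $w\mapsto V(K_1,\ldots,K_{n-1},Cw)$. The affine surface area of $K$ is $\Omega(K)=\int_{S^{n-1}}f_K^{n/(n+1)}du$, where $f_K$ is the density of the absolutely continuous part of $S(K,\cdot)$.

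\begin{Proposition}
Let $C\subset\F$ be a compact convex set with more than one point, and let $c_{n,C}$ be the right hand side of \eqref{eq_petty}. For all convex bodies $K,K_1,\ldots,K_{n-1}\subset W$,
\begin{gather*}
 \vol(K_1)\cdots\vol(K_{n-1})\vol(\Pi_C^*(K_1,\ldots,K_{n-1}))\leq c_{n,C},\\
 \vol(\Pi_CK)\geq c_{n,C}^{-1}\left(\frac{\Omega(K)}n\right)^{n+1}.
\end{gather*}
Equality holds for balls.
\end{Proposition}

\proof
Assume $0\in C$. For the first inequality, repeat \eqref{eq_duality} with $L=\Pi_C^*(K_1,\ldots,K_{n-1})$. In place of \eqref{eq_mink} use $V(K_1,\ldots,K_n)^n\geq\prod_i\vol(K_i)$, which follows from the Aleksandrov--Fenchel inequality \cite{schneider14}.

For the second we may assume $\Omega(K)>0$. Let $L_j$ be the star-shaped set with radial function $\min(f_K,j)^{1/(n+1)}$, so that $\vol(L_j)\to\Omega(K)/n$. Since $h_C(\langle u,w\rangle)=h_{\bar C}(\langle w,u\rangle)\geq0$, polar coordinates give
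\begin{align*}
 h(\Pi_CK,w)&\geq\frac1n\int_{S^{n-1}}h_{\bar C}(\langle w,u\rangle)\min(f_K(u),j)\,du\\
 &=\frac{n+1}n\vol(L_j)\,h(\Gamma_{\bar C,1}L_j,w).
\end{align*}
By Theorem \ref{thm_centroid} and \eqref{eq_radius}, $\vol(\Pi_CK)\geq c_{n,C}^{-1}\vol(L_j)^{n+1}$, and we let $j\to\infty$. The statement about balls follows from $\Pi_CB=\frac1n\kappa_{n-1}V_1(C)B$.
\endproof

Two questions are not answered here. One is whether part ii) of Theorem \ref{thm_orlicz} holds over $\HH$ for non-homogeneous $\Phi$. The other is whether balls minimize $\vol(\Pi_CK)$ among bodies of given volume when $C$ is not a zonoid.

\end{document}
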